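# Reconstruction in Ising Models Beyond Trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study when a spin of a ferromagnetic Ising model can be inferred from distant spins on a graph with cycles. We prove that the information inequality of Evans, Kenyon, Peres and Schulman holds on every graph, answering a question they posed in 2000. We then locate the reconstruction threshold on all hyperbolic lattices, including Cayley graphs of non-elementary hyperbolic groups and regular hyperbolic tessellations. It is a Kesten–Stigum threshold, determined by the growth of squared correlations, and linear statistics attain it. It is also strictly larger than the critical inverse temperature. Every such lattice therefore has an interval of temperatures in which Gibbs states are not unique but the free state is extremal.

## 1. Introduction

Let $V$ be a finite set, and let $\mathbf X=(X_i)_{i\in V}\in\{\pm1\}^V$ have the law

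$$
\mathbb P_{\beta,\mathbf Q,\boldsymbol\mu}(\mathbf X=\mathbf x)\propto\exp\Big(\frac\beta2\,\mathbf x^\top\mathbf Q\mathbf x+\boldsymbol\mu^\top\mathbf x\Big).\tag{1}
$$

Here $\beta>0$, the field $\boldsymbol\mu$ is arbitrary, and $\mathbf Q$ is symmetric with nonnegative entries and zero diagonal.

Now let $\mathbb G=(V,E)$ be an infinite, connected, locally finite graph with root $o$ and adjacency matrix $\mathbf Q$. The zero-field measures (1) on its finite induced subgraphs converge to a Gibbs measure $\mathbb P_\beta$, called the *free state*. We write $G_\beta(x,y)=\mathbb E_\beta X_xX_y$.

The *reconstruction problem* is to test

$$H_0:X_o=-1\quad\text{vs}\quad H_1:X_o=+1$$

from the spins at distance at least $n$ from $o$, as $n\to\infty$. The free state is an *extremal* Gibbs measure exactly when its tail $\sigma$-field is trivial. This means that distant spins carry asymptotically no information about any fixed finite set of spins.

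The problem is solved on trees. On the $(b+1)$-regular tree, the free state is extremal if and only if $b\tanh^2\beta\le1$. Above this threshold a linear statistic succeeds (Kesten and Stigum, 1966; Higuchi, 1977). The converse is due to Bleher, Ruiz and Zagrebnov (1995) and Ioffe (1996), with extensions to general trees by Evans, Kenyon, Peres and Schulman (2000) and Pemantle and Peres (2010). The proof of Evans et al. rests on the inequality

$$
I(X_v;\mathbf X_W)\le\sum_{w\in W}I(X_v;X_w)\tag{2}
$$

for mutual information. Among their concluding problems, they asked whether (2) holds on other graphs. Abbe and Boix-Adserà (2019) and Polyanskiy and Wu (2020) obtained bounds on graphs with cycles for synchronization, which is a different model.

Less is known about the free state on other nonamenable graphs; Lyons (2000) surveys the subject. Newman and Wu (1990), Wu (2000) and Schonmann (2001) found, for particular families, temperatures at which it is not the even mixture of the plus and minus states. Häggström, Jonasson and Lyons (2002) and Hutchcroft (2023) treat nonamenable planar graphs through duality. Such conclusions are weaker than extremality: on a regular tree, correlations decay at every temperature, while extremality fails at low temperature. We know of no earlier determination of the extremality threshold on a hyperbolic tessellation.

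Our method comes from signal detection. Deb, Mukherjee, Mukherjee and Yuan (2020) prove that certain fields cannot be detected by expanding a second moment into covariances under a field. They then use the GHS inequality to replace these by zero-field covariances. We apply this replacement to reconstruction. When the observations are revealed one at a time, the earlier ones act as an external field, so each new observation contributes at most its zero-field information. This field has mixed signs, so we use the extension of the GHS comparison due to Ding, Song and Sun (2023). Our results are as follows.

- **General Upper Bounds**

  (I) On transitive graphs, linear statistics reconstruct the root whenever correlations violate a spectral bound (Theorem 1).

- **General Lower Bounds**

  (I) Inequality (2) holds for every ferromagnetic Ising model (Theorem 2).

  (II) On any graph, the free state is extremal if squared correlations have vanishing sums over a sequence of cutsets (Theorem 3).

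- **Examples**

  (I) **Hyperbolic lattices.** The two bounds meet at a single threshold $\beta_{\rm KS}$ (Theorem 4), and $\beta_c<\beta_{\rm KS}$ (Theorem 5).

  (II) **Graphs with small spectral radius.** Every finitely generated nonamenable group has a Cayley graph on which the free state stays extremal beyond $\beta_c$ (Theorem 6).

### 1.1. Future scope

We do not decide extremality at the single point $\beta=\beta_{\rm KS}$. The case of trees suggests that it holds. We also leave open whether linear statistics attain the threshold on every transitive graph.

### 1.2. Organization

Section 2 states the general bounds and Section 3 applies them. Sections 4 and 5 prove the theorems of these two sections, respectively. Section 6 proves the auxiliary lemmas.

### 1.3. Notation

We write $d$ for graph distance, $|x|=d(o,x)$, and $B(x,m)$ for the closed ball of radius $m$. For an automorphism $g$ we put $|g|=|go|$. For $p\in\{1,2\}$ let

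$$\Sigma^{(p)}_n(\beta)=\sum_{|x|=n}G_\beta(o,x)^p.$$

For finite $\Lambda\subset V$, the zero-field correlation on the subgraph induced by $\Lambda$ is $G_{\beta,\Lambda}$, extended by zero outside $\Lambda\times\Lambda$. The critical point $\beta_c$ is the infimum of the $\beta$ with more than one zero-field Gibbs measure. The norm $\|\cdot\|$ is the operator norm on $\ell^2$. For a group $\Gamma$, the operator of left convolution by $f$ on $\ell^2(\Gamma)$ is $\lambda(f)$. Logarithms are natural.

## 2. General results

### 2.1. Upper Bounds: Linear Statistics

We say that *linear reconstruction is possible* if there is $c>0$ with the following property. For every $n$, some finite linear combination $Y_n$ of $\{X_x:|x|\ge n\}$ satisfies $\mathbb E_\beta Y_n^2=1$ and $\mathbb E_\beta Y_nX_o\ge c$. A weak limit point of $(Y_n)$ is then a nonconstant tail variable, so $\mathbb P_\beta$ is not extremal.

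**Theorem 1.** *Let a group $\Gamma$ act on $\mathbb G$ by automorphisms, transitively on $V$ and with finite vertex stabilizers. Let $f:\Gamma\to\mathbb R$ be finitely supported, with $f(g)=f(g^{-1})$. If*

$$\sum_{g\in\Gamma}f(g)\,G_\beta(o,go)>\|\lambda(f)\|,$$

*then linear reconstruction is possible.*

A related spectral obstruction for factors of i.i.d. processes appears in Backhausz, Szegedy and Virág (2015).

### 2.2. Lower Bounds: General Ferromagnetic Models

Let $I_{\boldsymbol\mu}$ denote mutual information under (1).

**Theorem 2.** *For every model (1) and all disjoint $A,W\subset V$,*

$$
I_{\boldsymbol\mu}(\mathbf X_A;\mathbf X_W)\le\sum_{a\in A}\sum_{w\in W}I_{\mathbf 0}(X_a;X_w)\le\sum_{a\in A}\sum_{w\in W}\big(\mathbb E_{\beta,\mathbf Q,\mathbf 0}X_aX_w\big)^2 .
$$

Taking $\boldsymbol\mu=\mathbf 0$ and $A=\{v\}$ gives (2), which is trivial when $v\in W$. It passes to the free state by taking limits.

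**Theorem 3.** *Let $V_n\uparrow V$ be finite sets, and let $\partial V_n$ be the set of vertices outside $V_n$ with a neighbor in $V_n$. If*

$$\liminf_{n\to\infty}\sum_{w\in\partial V_n}G_\beta(o,w)^2=0,$$

*then $\mathbb P_\beta$ is extremal. In particular, it is extremal if $\liminf_n\Sigma_n^{(2)}(\beta)=0$.*

## 3. Specific Examples

### 3.1. Hyperbolic Lattices

We call $\mathbb G$ a *hyperbolic lattice* if a non-elementary word-hyperbolic group $\Gamma$ acts on it by automorphisms, transitively on $V$ and with finite vertex stabilizers. All Cayley graphs of such groups are examples. So are the graphs of all regular tessellations of hyperbolic space by compact cells.

**Theorem 4.** *Let $\mathbb G$ be a hyperbolic lattice. The limit*

$$\varrho(\beta)=\lim_{n\to\infty}\Sigma_n^{(2)}(\beta)^{1/n}$$

*exists, and $\beta_{\rm KS}:=\sup\{\beta:\varrho(\beta)\le1\}$ is finite. Moreover:*

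*(a) If $\beta<\beta_{\rm KS}$, then $\mathbb P_\beta$ is extremal.*

*(b) If $\beta>\beta_{\rm KS}$, then linear reconstruction is possible, and $\mathbb P_\beta$ is not extremal.*

On the $(b+1)$-regular tree, $\varrho(\beta)=b\tanh^2\beta$, so this is the classical threshold. The next result shows that (a) always reaches into the region of non-uniqueness.

**Theorem 5.** *Let $\mathbb G$ be a hyperbolic lattice. There is $\beta_1>\beta_c$ such that $\|G_\beta\|<\infty$ for all $\beta\le\beta_1$. Consequently $\beta_c<\beta_{\rm KS}$.*

Thus every hyperbolic lattice has the following three regimes.

| Range | Gibbs measures | Free state |
|---|---|---|
| $\beta<\beta_c$ | unique | extremal |
| $\beta_c<\beta<\beta_{\rm KS}$ | not unique | extremal |
| $\beta>\beta_{\rm KS}$ | not unique | not extremal |

The operator bound in Theorem 5 is the Ising counterpart of a theorem of Hutchcroft (2019) on Bernoulli percolation. Our proof is different and uses a limiting measure on the boundary. The bound includes the bubble condition $\sum_xG_{\beta_c}(o,x)^2<\infty$, which is the standard hypothesis for mean-field critical exponents (Aizenman and Fernández, 1986; Schonmann, 2001).

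### 3.2. Graphs with Small Spectral Radius

**Theorem 6.** *Let $\mathbb G$ be $\Delta$-regular with $\|\mathbf Q\|\le\Delta/2$. On the nonempty interval*

$$\frac1{1+\Delta-\|\mathbf Q\|}<\tanh\beta<\frac1{\|\mathbf Q\|},$$

*Gibbs measures are not unique and $\mathbb P_\beta$ is extremal.*

Every finitely generated nonamenable group has a Cayley graph satisfying this hypothesis (Thom, 2015). The comparison of the two endpoints follows Benjamini and Schramm (1996). The new conclusion is extremality.

## 4. Proofs of Main Results

### 4.1. Some Supporting Lemmas

**Lemma 1** (Griffiths inequalities; see Friedli and Velenik, 2017). *The function $G_{\beta,\Lambda}(x,y)$ is nondecreasing in $\beta$ and in $\Lambda$, and increases to $G_\beta(x,y)$ as $\Lambda\uparrow V$. Also*

$$G_\beta(x,z)\ge G_\beta(x,y)\,G_\beta(y,z),\qquad G_\beta(x,y)\ge(\tanh\beta)^{d(x,y)}.$$

**Lemma 2** (FKG inequality; Ding, Song and Sun, 2023, Corollary 1.3). *For every $\boldsymbol\mu\in[-\infty,\infty]^V$ in (1),*

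$$0\le\mathrm{Cov}_{\beta,\mathbf Q,\boldsymbol\mu}(X_i,X_j)\le\mathbb E_{\beta,\mathbf Q,\mathbf 0}X_iX_j .$$

*An infinite field fixes the corresponding spin.*

**Lemma 3.** *Let $(Y,Z)\in\{\pm1\}^2$ have law proportional to $\exp(Kyz+ay+bz)$, where $K\ge0$ and $a,b\in\mathbb R$. Then*

$$I(Y;Z)\le\psi(K):=\int_0^K\frac{s}{\cosh^2s}\,ds,$$

*with equality if $a=b=0$.*

### 4.2. Proof of Theorem 1

The free state is $\Gamma$-invariant. Hence $\Gamma$ acts on $L^2(\mathbb P_\beta)$ by unitary operators $\pi(g)$ with $\pi(g)X_x=X_{gx}$. Put

$$T=\sum_gf(g)\pi(g),\qquad r=\|\lambda(f)\|.$$

Both $T$ and $\lambda(f)$ are self-adjoint with norm at most $\|f\|_1$. The hypothesis says that $\langle TX_o,X_o\rangle>r$.

Let $F(s)=\max(s-r,0)$ and $Z=F(T)X_o$. Since $F(s)\ge s-r$, we have $\mathbb E_\beta ZX_o>0$.

Choose polynomials $p_j\to F$ uniformly on $[-\|f\|_1,\|f\|_1]$. Then

$$\sum_gc_j(g)X_{go}=p_j(T)X_o\longrightarrow Z\quad\text{in }L^2,$$

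where $c_j=p_j(\lambda(f))\delta_e$ is finitely supported. The function $F$ vanishes on the spectrum of $\lambda(f)$, so $\|c_j\|_2\to0$.

For fixed $n$, only finitely many $g$ have $|g|<n$. Deleting their terms therefore does not change the limit $Z$. So $Z$ is an $L^2$ limit of finite linear combinations of $\{X_x:|x|\ge n\}$. Normalizing these proves the claim with $c=\mathbb E_\beta ZX_o/(2\|Z\|_2)$. ∎

### 4.3. Proof of Theorem 2

Enumerate $A=\{a_1,a_2,\dots\}$ and $W=\{w_1,w_2,\dots\}$. Two applications of the chain rule give

$$I_{\boldsymbol\mu}(\mathbf X_A;\mathbf X_W)=\sum_{i,j}I_{\boldsymbol\mu}\big(X_{a_i};X_{w_j}\,\big|\,X_{a_1},\dots,X_{a_{i-1}},X_{w_1},\dots,X_{w_{j-1}}\big).$$

Fix one term and fix the values of its conditioning spins. The conditional law is (1) with infinite fields at those spins. Under it, the pair $(X_{a_i},X_{w_j})$ has a strictly positive law, which we can write as a multiple of $\exp(Kyz+ay+bz)$.

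Subtract $a$ from the field at $a_i$ and $b$ from the field at $w_j$. The pair then has law proportional to $e^{Kyz}$, whose covariance is $\tanh K$. Lemma 2, applied to this modified field, gives

$$0\le\tanh K\le\mathbb E_{\beta,\mathbf Q,\mathbf 0}X_{a_i}X_{w_j}=:\tanh K_0 .$$

In zero field the pair has law proportional to $e^{K_0yz}$. By Lemma 3, the conditional information is at most

$$\psi(K)\le\psi(K_0)=I_{\mathbf 0}(X_{a_i};X_{w_j}).$$

Averaging over the conditioning spins and summing over $i,j$ proves the first inequality.

For the second, relative entropy is at most the $\chi^2$ divergence. The latter equals $\tanh^2K_0$ for the zero-field pair against the product of its marginals. ∎

### 4.4. Proof of Theorem 3

Fix a finite set $A$, and take $n$ with $A\subset V_n$. Apply Theorem 2 in finite volume and pass to the limit. Together with Lemma 1, this gives

$$I(\mathbf X_A;\mathbf X_{\partial V_n})\le\sum_{a\in A}\sum_{w\in\partial V_n}G_\beta(a,w)^2\le\sum_{a\in A}G_\beta(o,a)^{-2}\sum_{w\in\partial V_n}G_\beta(o,w)^2 .$$

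The right side has lower limit zero.

Let $D$ be an event determined by $\mathbf X_A$, and let $D'$ be a tail event. By the Markov property and Pinsker's inequality,

$$|\mathbb P_\beta(D\cap D')-\mathbb P_\beta(D)\mathbb P_\beta(D')|\le\mathbb E_\beta\big|\mathbb P_\beta(D\mid\mathbf X_{\partial V_n})-\mathbb P_\beta(D)\big|\le\sqrt{I(\mathbf X_A;\mathbf X_{\partial V_n})/2}.$$

Thus $D'$ is independent of every cylinder event, and so has probability zero or one. The last assertion is the case $V_n=B(o,n-1)$. ∎

### 4.5. Proof of Lemma 3

Let $P$ be the given law, with marginals $P_Y$ and $P_Z$. Its covariance $c_0$ is nonnegative because $K\ge0$. For $0\le c\le c_0$, set

$$P_c(y,z)=P_Y(y)P_Z(z)+\frac{c\,yz}4,\qquad K(c)=\frac14\sum_{y,z}yz\log P_c(y,z).$$

These laws are strictly positive and have the same marginals. Also $P_{c_0}=P$, $K(0)=0$ and $K(c_0)=K$. Writing $I(c)$ for the mutual information of $P_c$, differentiation gives

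$$I'(c)=K(c),\qquad K'(c)=\frac1{16}\sum_{y,z}\frac1{P_c(y,z)}.$$

Put $u=\sqrt{P_c(1,1)P_c(-1,-1)}$ and $v=\sqrt{P_c(1,-1)P_c(-1,1)}$, so that $u/v=e^{2K(c)}$. The arithmetic–geometric mean inequality gives $2u+2v\le1$, and also

$$\sum_{y,z}\frac1{P_c(y,z)}\ge\frac2u+\frac2v\ge\Big(\frac2u+\frac2v\Big)(2u+2v)=16\cosh^2K(c).$$

Therefore

$$I(c_0)=\int_0^{c_0}K(c)\,dc\le\int_0^{c_0}\frac{K(c)K'(c)}{\cosh^2K(c)}\,dc=\psi(K).$$

When the marginals are uniform, all these inequalities are equalities. ∎

## 5. Proofs of Theorems 4–6

### 5.1. Some Auxiliary Lemmas

Except in Lemma 7 and Section 5.4, $\mathbb G$ is a hyperbolic lattice of degree $\Delta$. Write

$$(x|y)=\tfrac12\big(|x|+|y|-d(x,y)\big)$$

for the Gromov product. The graph is quasi-isometric to $\Gamma$ and has exponential growth. We use the following standard facts. For (H1)–(H4), see Ghys and de la Harpe (1990, Chapters 7 and 8).

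**(H1)** There is $\delta\ge0$ such that $(x|z)\ge\min\{(x|y),(y|z)\}-\delta$ for all vertices $x,y,z$.

**(H2)** The space $\overline V=V\cup\partial\Gamma$ is compact and metrizable, and $\Gamma$ acts on it by homeomorphisms. If $z_j\to\xi\in\partial\Gamma$ and $(y_j|z_j)\to\infty$, then $y_j\to\xi$. In particular, Gromov products are bounded between two vertex sets with no common accumulation point in $\partial\Gamma$.

**(H3)** The group contains infinitely many loxodromic elements with pairwise disjoint pairs of fixed points. For such an element $b$, the orbit $\langle b\rangle o$ accumulates only at its fixed points $b^\pm$. Moreover, $b^m\xi\to b^+$ as $m\to\infty$ for every $\xi\in\partial\Gamma\setminus\{b^-\}$.

**(H4)** The stabilizer $H$ of a boundary point is finite or virtually cyclic. Thus $Ho$ has at most two accumulation points in $\partial\Gamma$.

**(H5)** (Rapid decay; de la Harpe, 1988; Jolissaint, 1990.) There are $C,s$ such that $\|\lambda(f)\|\le C(1+n)^s\|f\|_2$ whenever $f$ is supported on $\{g:|g|\le n\}$.

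The next two lemmas adapt an argument of Gouëzel (2014) for Green functions of random walks.

**Lemma 4.** *There is a three-element set $\mathcal F\subset\Gamma$ such that, for all $g\in\Gamma$ and $w\in V$, some $a\in\mathcal F$ satisfies $|gaw|\ge|g|+|w|$.*

We put $L=\max_{a\in\mathcal F}|a|$.

**Lemma 5.** *For $p\in\{1,2\}$, the limit $\varrho_p(\beta)=\lim_n\Sigma_n^{(p)}(\beta)^{1/n}$ exists. Moreover,*

$$\Sigma^{(p)}_n(\beta)\le C(\beta)\,\varrho_p(\beta)^n\qquad(n\ge1),$$

*where $C(\beta)$ is finite and nonincreasing in $\beta$.*

The main geometric lemma says that bounded sphere sums cannot concentrate in one direction.

**Lemma 6.** *Fix $p\in\{1,2\}$ and $\beta$ with $\sup_n\Sigma_n^{(p)}(\beta)<\infty$. For integers $R\ge1$, define*

$$\nu_R=\frac1R\sum_{R\le|x|\le2R}G_\beta(o,x)^p\,\delta_x .$$

*Then $\varepsilon_R:=\sup_{z\in V}\nu_R\{x:(x|z)\ge R/4\}$ tends to $0$ as $R\to\infty$.*

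The following is a form of the exponential steepness of Grimmett and Piza (1997).

**Lemma 7.** *For $0<\beta'<\beta$ there is $\kappa>0$ such that, on every graph $\mathbb G$,*

$$G_{\beta'}(o,x)\le G_\beta(o,x)\,\big(2G_\beta(o,x)\big)^\kappa\qquad(x\in V).$$

**Lemma 8.** *(i) (Simon, 1980; Lieb, 1980.) For finite sets $S\subset\Lambda$, $x\in S$ and $y\in\Lambda$,*

$$G_{\beta,\Lambda}(x,y)\le G_{\beta,S}(x,y)+\beta\sum_{\substack{u\in S,\ v\in\Lambda\setminus S\\ u\sim v}}G_{\beta,S}(x,u)\,G_{\beta,\Lambda}(v,y).$$

*(ii) (Aizenman, Barsky and Fernández, 1987; Duminil-Copin and Tassion, 2016.) On a transitive graph, $\beta_c>0$, and $\sum_xG_\beta(o,x)<\infty$ for every $\beta<\beta_c$.*

### 5.2. Proof of Theorem 4

By Lemmas 5 and 1, $\varrho=\varrho_2$ exists and is nondecreasing. The bound $G_\beta(o,x)\ge(\tanh\beta)^{|x|}$ and exponential growth give $\varrho(\beta)>1$ for large $\beta$. Hence $\beta_{\rm KS}<\infty$.

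**(a)** Let $\beta'<\beta_{\rm KS}$. Choose $\beta>\beta'$ with $\varrho(\beta)\le1$. By Lemma 5, the sums $\Sigma_n^{(2)}(\beta)$ are bounded. If their lower limit is zero, the same holds at $\beta'$, and Theorem 3 finishes the proof. We may therefore assume that

$$0<c_0\le\Sigma_n^{(2)}(\beta)\le C_0\qquad\text{for all }n.\tag{3}$$

We claim that $M_n:=\max_{|x|=n}G_\beta(o,x)$ tends to zero. Otherwise there are $c>0$ and vertices $x=go$, with $R=|x|$ arbitrarily large, such that $G_\beta(o,x)\ge c$.

For each $w$ with $|w|\le R/2$, choose $a\in\mathcal F$ by Lemma 4 and put $y=gaw$. Then $|y|\ge R+|w|$ and $d(x,y)\le L+|w|$. For $R\ge2L$ it follows that

$$R\le|y|\le2R,\qquad(y|x)\ge R-L/2\ge R/4 .$$

Lemma 1 gives $G_\beta(o,y)\ge c(\tanh\beta)^LG_\beta(o,w)$. Each $y$ arises from at most three vertices $w$. Taking $p=2$ in Lemma 6 and using (3), we obtain

$$\varepsilon_R\ge\frac{c^2(\tanh\beta)^{2L}}{3R}\sum_{0\le m\le R/2}\Sigma_m^{(2)}(\beta)\ge\frac{c^2(\tanh\beta)^{2L}c_0}{6}.$$

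This contradicts Lemma 6 and proves the claim.

Lemma 7 now gives $\Sigma_n^{(2)}(\beta')\le C_0(2M_n)^{2\kappa}\to0$. By Theorem 3, $\mathbb P_{\beta'}$ is extremal.

**(b)** Let $f_n(g)=G_\beta(o,go)\mathbf 1\{|g|=n\}$, which is symmetric and finitely supported. With $N_0$ the order of the stabilizer of $o$,

$$\sum_gf_n(g)\,G_\beta(o,go)=\|f_n\|_2^2=N_0\,\Sigma_n^{(2)}(\beta).$$

Since $\varrho(\beta)>1$, the norm $\|f_n\|_2$ grows exponentially. For large $n$, (H5) therefore gives

$$\|f_n\|_2^2>C(1+n)^s\|f_n\|_2\ge\|\lambda(f_n)\|.$$

Theorem 1 applies. ∎

### 5.3. Proof of Theorem 5

*Step 1: bounded sphere sums at $\beta_c$.* For $\beta<\beta_c$, Lemma 8(ii) gives $\varrho_1(\beta)\le1$. Exponential growth gives $\varrho_1(\beta)>1$ for large $\beta$, so $\beta_c<\infty$. By Lemma 5,

$$\Sigma_n^{(1)}(\beta)\le C_1:=C(\beta_c/2)\qquad\text{for }\beta_c/2\le\beta<\beta_c .$$

The finite-volume correlations are continuous in $\beta$ and monotone in both $\beta$ and $\Lambda$. Hence $G_{\beta_c}=\sup_{\beta<\beta_c}G_\beta$, and the bound also holds at $\beta_c$.

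*Step 2: a kernel of small norm.* Define the symmetric kernel

$$K_R(x,y)=\frac1R\,G_{\beta_c}(x,y)\,\mathbf 1\{R\le d(x,y)\le2R\}.$$

Its row sums are at most $2C_1$. We show that $\|K_R\|\to0$.

Fix $x$. Call $y$ *backward* if

$$\tfrac12\big(|x|+d(x,y)-|y|\big)\ge R/4 .$$

The left side is the Gromov product of $o$ and $y$ based at $x$. By transitivity and Lemma 6 with $p=1$, backward vertices have total $K_R(x,\cdot)$-mass at most $\varepsilon_R$.

On the support of $K_R(x,\cdot)$, every vertex satisfies $|y|\ge|x|-2R$. Those that are not backward satisfy $|y|\ge|x|+R/2$. For $\theta>0$ and $h(x)=e^{-\theta|x|/R}$, it follows that

$$\sum_yK_R(x,y)h(y)\le\big(2C_1e^{-\theta/2}+\varepsilon_Re^{2\theta}\big)h(x).$$

By Schur's test, $\|K_R\|\le2C_1e^{-\theta/2}+\varepsilon_Re^{2\theta}$. Letting $R\to\infty$ and then $\theta\to\infty$ proves the assertion.

*Step 3: passing beyond $\beta_c$.* When $d(x,v)=m+1$ with $R\le m<2R$, put

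$$\Phi_\beta(x,v)=\frac\beta R\sum_{u\sim v,\ d(x,u)=m}G_{\beta,B(x,m)}(x,u),$$

and set $\Phi_\beta(x,v)=0$ otherwise. Lemma 1 gives the entrywise bound

$$\Phi_{\beta_c}\le\frac{\Delta\beta_c}{\tanh\beta_c}K_R .$$

By Step 2, we may fix $R$ with $\|\Phi_{\beta_c}\|<1$. The kernel $\Phi_\beta$ is $\Gamma$-invariant, has finite range, and has entries continuous in $\beta$. It is therefore continuous in operator norm, and $\|\Phi_{\beta_1}\|<1$ for some $\beta_1>\beta_c$.

Let $\Lambda$ be finite and $x\in\Lambda$. Apply Lemma 8(i) with $S=B(x,m)\cap\Lambda$ and average over $R\le m<2R$. Monotonicity in the volume gives

$$G_{\beta_1,\Lambda}(x,y)\le\mathbf 1\{d(x,y)\le2R\}+(\Phi_{\beta_1}G_{\beta_1,\Lambda})(x,y).$$

This also holds trivially if $x$ or $y$ lies outside $\Lambda$. All the kernels are nonnegative, and $\|G_{\beta_1,\Lambda}\|$ is finite. Taking norms yields

$$\|G_{\beta_1,\Lambda}\|\le\frac{|B(o,2R)|}{1-\|\Phi_{\beta_1}\|}.$$

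Letting $\Lambda\uparrow V$ shows that $\|G_{\beta_1}\|<\infty$, and the same follows for smaller $\beta$ by monotonicity. In particular $\sum_xG_{\beta_1}(o,x)^2<\infty$, so $\varrho(\beta_1)\le1$ and $\beta_{\rm KS}\ge\beta_1>\beta_c$. ∎

### 5.4. Proof of Theorem 6

Put $t=\tanh\beta$. The walk bound of Fisher (1967) gives $G_\beta\le\sum_{k\ge0}(t\mathbf Q)^k$ entrywise. If $t\|\mathbf Q\|<1$, then $G_\beta(o,\cdot)\in\ell^2$, and Theorem 3 gives extremality.

Every finite set $S$ has

$$\Delta|S|-\mathbf 1_S^\top\mathbf Q\mathbf 1_S\ge(\Delta-\|\mathbf Q\|)\,|S|$$

boundary edges. The isoperimetric bound of Benjamini and Schramm (1996) then shows that the bond percolation threshold is at most $1/(1+\Delta-\|\mathbf Q\|)$.

The wired FK–Ising measure dominates bond percolation with parameter $t$ (Grimmett, 2006). For $t$ above this threshold it percolates, so the plus and minus states differ. Finally, the interval is nonempty because $\|\mathbf Q\|\le\Delta/2$. ∎

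## 6. Proofs of Auxiliary Lemmas

### 6.1. Proof of Lemma 4

Choose three loxodromic elements $b_1,b_2,b_3$ with six distinct fixed points. By (H2) and (H3), there is $K_0$ such that

$$(b_i^mo\,|\,b_j^{m'}o)\le K_0\qquad\text{for }i\ne j\text{ and }m,m'\in\mathbb Z.$$

Put $K_1=K_0+\delta$. Let $\mathcal F=\{a_1,a_2,a_3\}$, where $a_i$ is a power of $b_i$ with $|a_i|>4K_1+2\delta$.

By (H1), at most one $a\in\mathcal F$ has $(g^{-1}o|ao)>K_1$, and at most one has $(a^{-1}o|w)>K_1$. Choose $a$ for which both products are at most $K_1$. Then

$$|aw|\ge|a|+|w|-2K_1,\qquad(ao|aw)=|a|-(a^{-1}o|w)>K_1+\delta .$$

Since $(g^{-1}o|ao)\le K_1$, another use of (H1) forces $(g^{-1}o|aw)\le K_1+\delta$. Hence

$$|gaw|=|g|+|aw|-2(g^{-1}o|aw)\ge|g|+|w|+|a|-4K_1-2\delta\ge|g|+|w|.\qquad∎$$

### 6.2. Proof of Lemma 5

Write $u_n=\Sigma_n^{(p)}(\beta)$ and $t=\tanh\beta$. Each vertex at distance $n+1$ from $o$ has a neighbor at distance $n$. Lemma 1 therefore gives

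$$u_{n+1}\le\Delta t^{-p}u_n.\tag{4}$$

For each vertex $x$, fix $g_x\in\Gamma$ with $g_xo=x$. Given $|x|=n$ and $|w|=m$, choose $a$ by Lemma 4 and put $y=g_xaw$. Then

$$n+m\le|y|\le n+m+L,\qquad G_\beta(o,y)\ge t^L\,G_\beta(o,x)\,G_\beta(o,w).$$

Since $d(x,y)\le m+L$, we have $(x|y)\ge n-L/2$. If $x'$ is another first coordinate producing the same $y$, then (H1) gives $d(x,x')\le L+2\delta$. Given $y$, $x$ and $a$, the vertex $w$ is determined. Each $y$ thus has at most $3|B(o,L+2\delta)|$ preimages.

Summing over $x$ and $w$ and using (4), we obtain $u_nu_m\le C(\beta)\,u_{n+m}$, where

$$C(\beta)=3\,|B(o,L+2\delta)|\,(L+1)\,\Delta^L\,t^{-4L}.$$

So $u_n/C(\beta)$ is supermultiplicative. By Fekete's lemma,

$$\lim_nu_n^{1/n}=\sup_{n\ge1}\big(u_n/C(\beta)\big)^{1/n},$$

and this limit is at most $\Delta$. Both assertions follow. ∎

### 6.3. Proof of Lemma 6

We take a boundary limit, in the spirit of Patterson (1976), and show that it has no atoms. Put $C_0=\sup_n\Sigma_n^{(p)}(\beta)$ and $\gamma(g)=G_\beta(o,go)^p$.

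*Step 1: an atom.* Suppose the lemma fails. Then there are $\varepsilon>0$, $R_j\to\infty$ and vertices $z_j$ such that

$$\nu_{R_j}\{x:(x|z_j)\ge R_j/4\}\ge\varepsilon .$$

In particular $|z_j|\to\infty$. The measures have mass at most $2C_0$. After passing to a subsequence, $z_j\to\xi\in\partial\Gamma$ and $\nu_{R_j}\to\nu$ weakly on $\overline V$.

By (H2), every closed neighborhood of $\xi$ eventually contains the displayed sets. It therefore has $\nu$-mass at least $\varepsilon$. Shrinking the neighborhood gives $\nu\{\xi\}\ge\varepsilon$.

*Step 2: translates of the atom.* Fix $g\in\Gamma$. Lemma 1 gives $G_\beta(o,gx)^p\ge\gamma(g)\,G_\beta(o,x)^p$. The image under $g$ of the annulus $\{R\le|x|\le2R\}$ lies in that annulus together with at most $2|g|$ further spheres. Hence, for continuous $\varphi:\overline V\to[0,1]$,

$$\int\varphi\,d\nu_R\ge\gamma(g)\int\varphi(gx)\,d\nu_R(x)-\frac{2|g|C_0}R .$$

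In the limit, $\nu\ge\gamma(g)\,g_*\nu$. Thus

$$\nu\{g\zeta\}\ge\gamma(g)\,\nu\{\zeta\}\qquad(g\in\Gamma,\ \zeta\in\partial\Gamma).\tag{5}$$

*Step 3: summing over the orbit.* Let $H_1$ be the stabilizer of $\xi_1:=\xi$. By (H4), the set $\mathcal A$ of boundary accumulation points of $H_1o$ has at most two elements. By (H3), there is $b\in\Gamma$ with $b\mathcal A\cap\mathcal A=\emptyset$: take a high power of a loxodromic element whose fixed points avoid $\mathcal A$.

The point $\xi_2=b\xi$ is also an atom, by (5). Its stabilizer is $H_2=bH_1b^{-1}$, and the orbit $H_2o$ has accumulation set $b\mathcal A$. By (H2),

$$K:=\sup\{(a_1o|a_2o):a_1\in H_1,\ a_2\in H_2\}<\infty .$$

Call $g\in\Gamma$ *$i$-reduced* if $(g^{-1}o|ao)\le K+\delta$ for all $a\in H_i$. By (H1), every $g$ is $i$-reduced for at least one $i\in\{1,2\}$. For such $g$,

$$|ga|\ge|g|+|a|-2(K+\delta)\qquad(a\in H_i).$$

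Suppose $g$ and $ga$ are both $i$-reduced, with $a\in H_i$. Apply this inequality to the pairs $(g,a)$ and $(ga,a^{-1})$ and add. The result is $|a|\le2(K+\delta)$. Each coset $gH_i$ thus contains at most $N$ elements that are $i$-reduced, where

$$N=\big|\{a\in\Gamma:|a|\le2(K+\delta)\}\big|<\infty .$$

Distinct cosets send $\xi_i$ to distinct points. By (5),

$$\nu\{\xi_i\}\sum_{g\ i\text{-reduced}}\gamma(g)\le N\,\nu(\overline V)<\infty\qquad(i=1,2).$$

It follows that $\sum_g\gamma(g)<\infty$, and so $\sum_xG_\beta(o,x)^p<\infty$. The total mass of $\nu_R$ then tends to zero. This contradicts $\nu\{\xi\}\ge\varepsilon$. ∎

### 6.4. Proof of Lemma 7

It suffices to work on a finite connected subgraph containing $o$ and $x$, with $\kappa$ independent of the subgraph. We use standard properties of the FK representation (Grimmett, 2006).

Let $\phi_b$ be the FK–Ising measure at inverse temperature $b$, with weights proportional to $(e^{2b}-1)^{|\omega|}2^{k(\omega)}$. Here $|\omega|$ counts open edges and $k(\omega)$ counts components. The correlation of $X_o$ and $X_x$ equals $\phi_b(D)$, where $D=\{o\leftrightarrow x\}$.

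Let $H(\omega)$ be the least number of edges that must be opened for $D$ to occur. The function $|\omega|+H$ is increasing, and $H=0$ on $D$. The FKG inequality gives $\mathrm{Cov}_{\phi_b}(|\omega|,\mathbf 1_D)\ge\phi_b(H)\,\phi_b(D)$. Therefore

$$\frac d{db}\log\phi_b(D)=\frac2{1-e^{-2b}}\cdot\frac{\mathrm{Cov}_{\phi_b}(|\omega|,\mathbf 1_D)}{\phi_b(D)}\ge2\,\phi_b(H).\tag{6}$$

Set $\beta''=(\beta+\beta')/2$ and

$$\eta=\min\{e^{-2\beta''}-e^{-2\beta},\ \tanh\beta-\tanh\beta''\}\in(0,1).$$

Given the other edges, an edge is open under $\phi_b$ with probability $1-e^{-2b}$ if its endpoints are otherwise connected, and with probability $\tanh b$ if not. For $b\le\beta''$, each of these probabilities increases by at least $\eta$ when $b$ is replaced by $\beta$.

The monotone coupling of heat-bath chains then shows that $\phi_\beta$ dominates the union of a $\phi_b$ configuration and an independent Bernoulli$(\eta)$ configuration. Consequently, for every integer $k\ge0$,

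$$q:=\phi_\beta(D)\ge\eta^k\,\phi_b(H\le k).$$

If $q\ge1/2$, the lemma follows from monotonicity in $\beta$. Otherwise take $k=\lfloor\log(1/(2q))/\log(1/\eta)\rfloor$. Then $\phi_b(H\le k)\le1/2$, so

$$2\,\phi_b(H)\ge k+1\ge\frac{\log(1/(2q))}{\log(1/\eta)} .$$

Integrating (6) over $[\beta',\beta'']$ and using $\phi_{\beta''}(D)\le q$ gives $\phi_{\beta'}(D)\le q(2q)^\kappa$, with $\kappa=(\beta''-\beta')/\log(1/\eta)$. ∎
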